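\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}{Fact}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\PS}{\mathsf{PSPACE}}
\newcommand{\CH}{\mathsf{CH}}

\begin{document}

\title{Hilbert's tenth problem over $\F_q[[t]]$ is PSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Whether a system of polynomial equations has a solution in the power series ring $\F_q[[t]]$ has long been known to be decidable. We determine the complexity of this problem: it is $\PS$-complete for every finite field $\F_q$. The same holds for testing whether a projective variety has a point over the local field $\F_q((t))$, and for solving polynomial congruences modulo $t^k$ with $k$ in binary.

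The algorithm is deterministic and allows $\F_q$ to be part of the input. It makes no assumption on the dimension or the singularities of the system. We use Cartier operators to show that a solvable system has a sufficiently precise approximate solution which can be described by polynomially many bits.
\end{abstract}

\maketitle

\noindent{\bf MSC 2020 Classification:} Primary-- 11U05, 68Q17, 68W30. Secondary-- 11D88, 13A35, 13B40.

\noindent{\bf Keywords:} Hilbert's tenth problem, power series, local field, Cartier operator, Greenberg approximation, polynomial space.

\section{Introduction}

The difficulty of solving polynomial equations depends greatly on where the solutions are sought. Over $\Z$ this is Hilbert's tenth problem, and there is no algorithm \cite{Mat}. There is none over the polynomial ring $\F_q[t]$ either \cite{Den}. One therefore turns to the completions of these rings, where solvability can be decided. Local solvability is usually the first thing to be tested about a Diophantine equation.

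Over the archimedean local fields the cost of this test has been studied closely. Real and complex solvability are in $\PS$ \cite{Can88}. Both were recently placed in the counting hierarchy $\CH\subseteq\PS$: the complex case by Andrews, Garg and Schost \cite{AGS}, and the real case in \cite{Mei,OAI}.

This paper is about positive characteristic. Fix a finite field $\F=\F_q$ of characteristic $p$, and write $\cO:=\F[[t]]$ and $K:=\F((t))$. {\em Hilbert's tenth problem over $\cO$} is the following question: given $f_1,\ldots,f_m\in\F[t,X_1,\ldots,X_n]$, is there an $x\in\cO^n$ with
\[ f_1(t,x)=\cdots=f_m(t,x)=0\;? \]
Greenberg \cite{Gre} proved that it suffices to solve the system modulo a large enough power $t^N$. A suitable $N$ is computable, so the problem is decidable \cite{BDLD,DS}. It is $\mathsf{NP}$-hard, since $X^2=X$ forces a Boolean value. To our knowledge, neither a stronger lower bound nor a singly exponential algorithm was known. We close this gap.

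\smallskip\noindent
{\em Solvability of polynomial systems over $\F_q[[t]]$ can be decided in polynomial space, and every problem decidable in polynomial space reduces to it.}

\subsection{Our results}

The input polynomials may be given by lists of monomials or by division-free arithmetic circuits.

\begin{theorem}\label{thm-main}
For every finite field $\F$, Hilbert's tenth problem over $\F[[t]]$ is $\PS$-complete under polynomial-time many-one reductions.

Hardness holds for equations of total degree at most two. The upper bound holds even if $\F$ is part of the input, given by $p$ in binary and an irreducible polynomial over $\F_p$.
\end{theorem}

\noindent{\bf Remarks-- (1)} Solvability of the same systems over the algebraic closure of $\F(t)$ is in $\CH$ \cite{AGS}. So, unless $\CH=\PS$, our problem is strictly harder than that one, and than its real and complex counterparts.

{\bf (2)} The upper bound is for equations over $\cO$. It does not cover inequations, or equivalently unknowns that range over all of $K$.

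\smallskip
Two related problems have the same complexity.

\begin{corollary}\label{cor-main}
For every finite field $\F$, the following problems are $\PS$-complete.
\begin{enumerate}
\item Decide whether given forms with coefficients in $\F[t]$ have a common nontrivial zero over $K$. This is already hard for quadratic forms.
\item Given $f_1,\ldots,f_m$, and $k$ in binary, decide whether the $f_i$ have a common zero modulo $t^k$.
\end{enumerate}
\end{corollary}

On the way we need a singly exponential bound on the precision.

\begin{theorem}\label{thm-prec}
Let $f_1,\ldots,f_m\in\F[t,X_1,\ldots,X_n]$ have total degree at most $d$, where $d\ge3$. Put
\[ \Delta:=n(2n^2p)^{n+1}d,\qquad M:=((n+2)\Delta)^{n+1}+1,\qquad N:=(4npM)^{n+1}. \]
For every $k\ge1$, each solution modulo $t^{kN}$ is congruent modulo $t^k$ to a solution in $\cO^n$.
\end{theorem}

\subsection{Further remarks \& comparison}

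The explicit versions of Greenberg's theorem that we know of have a precision doubly exponential in $n$; see Rond \cite{Ron10,Ron}, where the first reference treats characteristic zero. Exhaustive search at such a precision takes triply exponential time. Even Theorem \ref{thm-prec} only gives the bound $\mathsf{NEXP}$, since a solution modulo $t^N$ has exponentially many coefficients. The main task is to avoid guessing them.

Much more is known in special cases. Roots of a polynomial in one unknown, modulo $t^k$, have a compact description that can be computed quickly \cite{BLQ,NRS}. Over the $p$-adic numbers, linear systems with valuation constraints are in $\mathsf{NP}$ \cite{GHW}.

The existential theory of the field $K$ is decidable when the constant $t$ is not allowed \cite{AF16}. With that constant, the published decision procedures assume resolution of singularities or a consequence of it \cite{DS,ADF}, or restrict the number of quantifiers \cite{AF26}. Corollary \ref{cor-main}(1) shows that this larger theory is $\PS$-hard. None of our proofs uses resolution.

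Several of our tools are classical. Finite-dimensional spaces stable under Cartier operators underlie Christol's theorem \cite{Chr}, in particular the proof by differentials due to Speyer and Bridy \cite{Bri}. The same contraction of degrees is used for test ideals in \cite{BMS}. Choosing coordinates with a largest Jacobian is familiar from \cite{NSW}, and our rescalings resemble N\'eron's smoothening process. The hardness proof combines arithmetization \cite{Sha} with the packing of exponentially many values into one register, as in \cite{HS}.

\subsection{Proof idea}

A {\em chart} is a tuple $g$ of $n$ polynomials over $\F[t,t^{-1}]$ with nonzero Jacobian $J$. Every rational function is a combination of $p$-th powers whose coefficients are monomials in $t$ and $g$. The $p$-th roots that occur are its {\em components}. Degrees stay bounded no matter how often we pass to components (Lemma \ref{lem-deg}). Thus one finite space of functions controls Taylor coefficients of all orders.

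For Theorem \ref{thm-prec}, we first find a large gap among the valuations of low-degree polynomials at an approximate solution. The polynomials above the gap are called tiny. Hensel's lemma makes a maximal independent family of them vanish exactly. At the new point, the components that contribute to a tiny polynomial are tiny again. This forces every tiny polynomial of low degree to vanish.

Next, let $x$ be a solution modulo $t^N$. To a chart $g$ we attach an integer $E$, its {\em defect} at $x$. We can move $g(x)$ freely by multiples of $t^{(n+1)E+2}$ and still have a solution (Lemma \ref{lem-ball}). So if $E$ is polynomially bounded, we may truncate $g(x)$ to polynomially many coefficients.

If $E$ is large, we exchange one entry of $g$ so that the valuation of the Jacobian drops by at least $E$ (Lemma \ref{lem-gain}). Each exchange is specified by polynomially many bits. A measure argument shows that, at a suitable nearby solution, all later exchanges together gain only $O(n^2E)$ plus a polynomial term. Hence the remaining gain essentially halves every $O(n^2)$ exchanges, and $O(n^2\log N)$ exchanges suffice. The solution is then recovered by linear algebra on exponentially large matrices, which takes polynomial space.

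For hardness, we use that a single equation over $\cO$ extracts an arithmetic progression of coefficients from a series. This lets us evaluate quantified Boolean formulas.

\section{Preliminaries}

Let $v$ be the $t$-adic valuation on $K$. Put $R:=\F[t,t^{-1},X]$, where $X=(X_1,\ldots,X_n)$ and $n\ge1$. We write $P(x)$ for $P(t,x)$. The degree of the monomial $t^aX^\alpha$ is $|a|+|\alpha|$, and $\deg P$ is the largest degree of a monomial of $P$. Thus $v(P(x))\ge-\deg P$ for $x\in\cO^n$. Finally, let $\Omega:=\{0,\ldots,p-1\}^n$, ordered coordinatewise.

\subsection{Charts and Cartier operators}

\begin{definition}[Chart]
A {\em chart} is a tuple $g\in R^n$ such that $J=J_g:=\det(\partial g_i/\partial X_j)\ne0$. Its degree is $\max_i\deg g_i$.
\end{definition}

Let $\theta_iP$ be the same determinant with $g_i$ replaced by $P$. The operators $\partial_i:=\theta_i/J$ are the partial derivatives with respect to $g$. That is, they are commuting derivations of $\F(t,X)$ over $\F(t)$, with $\partial_ig_i=1$ and $\partial_ig_j=0$ for $j\neq i$.

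Since $dt\wedge dg=J\,dt\wedge dX\neq0$ and $\F$ is perfect, $(t,g)$ is a $p$-basis of $\F(t,X)$. So every $h\in\F(t,X)$ has a unique expansion
\begin{equation}\label{eq-exp}
h=\sum_{a=0}^{p-1}\sum_{\beta\in\Omega}t^ag^\beta\,(\Lambda_{a,\beta}h)^p .
\end{equation}
We call $\Lambda_{a,\beta}h$ the {\em components} of $h$. The maps $\Lambda_{a,\beta}$ are $\F_p$-linear. Let $\omega:=(p-1,\ldots,p-1)$. The map
\[ h\,dt\wedge dg\;\longmapsto\;(\Lambda_{p-1,\omega}h)\,dt\wedge dg \]
is the Cartier operator on forms of top degree. It does not depend on the choice of the $p$-basis \cite[Sec.~1.3]{BK}.

\begin{lemma}[Degree bounds]\label{lem-deg}
Let $g$ be a chart of degree at most $\delta$, where $\delta\ge3$. Let $P\in R$ have degree at most $D:=(n+1)\delta$.
\begin{enumerate}
\item Each component of $P/J$ has the form $P'/J$, with $P'\in R$ and $\deg P'\le D$.
\item For $\alpha\in\Omega$ we have $\partial^\alpha(P/J)=P_\alpha/J^{2|\alpha|+1}$, with $P_\alpha\in R$ and $\deg P_\alpha\le2n^2p\delta$.
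\end{enumerate}
If $P$ and all $g_i$ lie in $\F[t,X]$, then so do $P'$ and $P_\alpha$.
\end{lemma}
\begin{proof}
(1) Let $C$ be the operator $\Lambda_{p-1,\omega}$ of the chart $X$. It sends $c\,t^bX^\alpha$ to $c^{1/p}t^{(b-p+1)/p}X^{(\alpha-\omega)/p}$ when these exponents are integers, and to $0$ otherwise. So it preserves $R$ and $\F[t,X]$, and $\deg C(Q)\le1+(\deg Q)/p$.

By \eqref{eq-exp}, $\Lambda_{a,\beta}h=\Lambda_{p-1,\omega}(t^{p-1-a}g^{\omega-\beta}h)$. Independence of the $p$-basis now gives
\[ J\cdot\Lambda_{a,\beta}(P/J)=C(t^{p-1-a}g^{\omega-\beta}P). \]
The argument of $C$ has degree at most $D+(p-1)(n\delta+1)\le pD-2(p-1)\le pD-p$. This proves (1).

(2) Let $\mathbf e_i$ be the $i$-th unit vector. We have $P_0=P$ and
\begin{equation}\label{eq-rec}
P_{\alpha+\mathbf e_i}=J\,\theta_iP_\alpha-(2|\alpha|+1)P_\alpha\,\theta_iJ .
\end{equation}
Each step adds at most $2n\delta$ to the degree, and $D+2n\delta\cdot n(p-1)\le2n^2p\delta$.
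\end{proof}

The next lemma is the place where we use that $x$ has coordinates in $K$, and not in a ramified extension.

\begin{lemma}[Derivatives bound components]\label{lem-comp}
Let $h=P/J$ with $P\in R$, and let $x\in\cO^n$ with $J(x)\ne0$. For all $a,\beta$,
\[ a+p\cdot v\big((\Lambda_{a,\beta}h)(x)\big)\;\ge\;\min_{\alpha\in\Omega,\ \alpha\ge\beta}v\big(g(x)^{\alpha-\beta}\,(\partial^\alpha h)(x)\big). \]
\end{lemma}
\begin{proof}
Put $h_\beta:=\sum_at^a(\Lambda_{a,\beta}h)^p$. Then $h=\sum_\beta h_\beta g^\beta$, and every $\partial_i$ kills $h_\beta$. Taylor's formula for the polynomial $\sum_\beta h_\beta Z^\beta$ at $Z=g$ gives
\[ h_\beta=\sum_{\alpha\in\Omega,\ \alpha\ge\beta}\binom{\alpha}{\beta}(-g)^{\alpha-\beta}\,\frac{\partial^\alpha h}{\alpha!}. \]
So $v(h_\beta(x))$ is at least the stated minimum. The nonzero terms $t^a(\Lambda_{a,\beta}h)(x)^p$ of $h_\beta(x)$ have valuations that are distinct modulo $p$. Hence each of them has valuation at least $v(h_\beta(x))$.
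\end{proof}

\subsection{Some standard facts}

\begin{fact}[Algebraic relation]\label{fact-rel}
Let $\Delta\ge1$ and $M:=((n+2)\Delta)^{n+1}+1$. Any $n+2$ polynomials in $\F[t,X]$ of degree at most $\Delta$ satisfy a nonzero polynomial relation over $\F$ with individual degrees less than $M$.
\end{fact}

Indeed, there are $M^{n+2}$ such monomials in them, all lying in a space of dimension at most $((n+2)\Delta M)^{n+1}<M^{n+2}$.

\begin{fact}[Hensel's lemma]\label{fact-hensel}
Let $G_1,\ldots,G_r\in\cO[X]$ and $x\in\cO^n$. Suppose some $r\times r$ minor of $(\partial G_i/\partial X_j)$ has valuation $e$ at $x$, and $v(G_i(x))\ge k>2e$ for all $i$. Then the $G_i$ have a common zero $x'\in\cO^n$ with $x'\equiv x\bmod t^{k-e}$.
\end{fact}

Normalize the Haar measure on $K^n$ so that $\cO^n$ has measure $1$. The inverse function theorem and the change of variables formula \cite[Chs.~2, 7]{Igu} give the following.

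\begin{fact}[Change of variables]\label{fact-meas}
Let $U\subseteq K^n$ be open and $\varphi:U\to\cO^n$ be analytic. Suppose that the Jacobian determinant of $\varphi$ has valuation at most $-k$ everywhere, and that each fibre has at most $c$ points. Then $U$ has measure at most $c\,q^{-k}$.
\end{fact}

Let $\sigma$ denote the size of the input. A {\em step} is a computation whose input and output have length $2^{\sigma^{O(1)}}$ and whose work space is $\sigma^{O(1)}$.

\begin{fact}[Polynomial space]\label{fact-space}
A composition of polynomially many steps, all obeying the same bounds, runs in polynomial space. Each of the following is a step, on objects of size $2^{\sigma^{O(1)}}$ over a finite field: adding or multiplying dense polynomials or matrices, solving a linear system, computing a kernel, and selecting a basis from a spanning set.
\end{fact}

For the first assertion, recompute each bit of an intermediate result when it is needed. The second holds because these tasks are in $\mathsf{NC}$ \cite{BGH,Mul}, and hence in polylogarithmic space \cite{Bor}.

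\section{Proof of main results}

\subsection{From approximate to exact solutions-- Proof of Theorem \ref{thm-prec}}

Let $\Delta,M,N,k$ be as in Theorem \ref{thm-prec}, and put $\Gamma:=4np$. The following lemma is a quantitative form of Abhyankar's inequality between the rank of a valuation and the transcendence degree.

\begin{lemma}[Gap]\label{lem-gap}
For every $x\in\cO^n$ there is an integer $T\in[k,kN]$ such that no $P\in\F[t,X]$ of degree at most $\Delta$ has $v(P(x))\in[T,\Gamma T]$.
\end{lemma}
\begin{proof}
Try $T=k(\Gamma M)^i$ for $0\le i\le n+1$. If all of these fail, we get $n+2$ polynomials whose valuations $e_i$ at $x$ are finite and positive, with $e_{i+1}\ge Me_i$. Then $(M-1)(e_0+\cdots+e_i)<e_{i+1}$. So the monomials in these polynomials with exponents below $M$ have pairwise distinct valuations at $x$. They are therefore linearly independent over $\F$, contradicting Fact \ref{fact-rel}.
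\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-prec}]
Let $x\in\cO^n$ solve the system modulo $t^{kN}$, and take $T$ from Lemma \ref{lem-gap}. Call a polynomial $P\in\F[t,X]$ of degree at most $\Delta$ {\em tiny} if $v(P(x))>\Gamma T$. Otherwise $v(P(x))<T$. All the $f_i$ are tiny.

\smallskip\noindent{\em Choosing a chart.}
Put $\delta_j:=(2n^2p)^jd$ for $0\le j\le n+1$. Let $r_j$ be the largest $r\ge0$ for which there are $r$ tiny polynomials of degree at most $\delta_j$ whose Jacobian matrix in $X$ has an $r\times r$ minor that is not tiny. All such minors have degree at most $\Delta$, and the empty minor is $1$. As $0\le r_0\le\cdots\le r_{n+1}\le n$, we have $r_j=r_{j+1}=:r$ for some $j\le n$.

Let $G_1,\ldots,G_r$ attain $r_j$. Renumber the variables so that the minor uses $X_1,\ldots,X_r$. Then
\[ g:=(G_1,\ldots,G_r,X_{r+1},\ldots,X_n) \]
is a chart, and $J$ is this minor. By Fact \ref{fact-hensel}, there is a common zero $x'\in\cO^n$ of the $G_i$ with $v(x_i'-x_i)>(\Gamma-1)T$ for all $i$. In particular $x'\equiv x\bmod t^k$. At $x'$, tiny polynomials have valuation greater than $(\Gamma-1)T$. The other polynomials of degree at most $\Delta$ still have valuation less than $T$.

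\smallskip\noindent{\em Tiny functions have tiny components.}
Let $V$ be the set of all $P/J$ with $P$ tiny and $\deg P\le(n+1)\delta_j$. Let $\Omega'\subseteq\Omega$ consist of the indices whose first $r$ entries vanish. We claim that $\Lambda_{a,\beta}V\subseteq V$ for all $a$ and all $\beta\in\Omega'$.

Suppose that $A$ is tiny, $\deg A\le\delta_{j+1}$, and $i>r$. Up to sign, $\theta_iA$ is an $(r+1)\times(r+1)$ minor of the Jacobian matrix of $(G_1,\ldots,G_r,A)$. Since $r_{j+1}=r$, it is tiny.

Now let $h=P/J\in V$. By Lemma \ref{lem-deg}(2), each $P_\alpha$ has degree at most $\delta_{j+1}$. So \eqref{eq-rec} and induction show that $P_\alpha$ is tiny for all $\alpha\in\Omega'$. For these $\alpha$,
\[ v\big((\partial^\alpha h)(x')\big)>(\Gamma-1)T-(2n(p-1)+1)T\ge2pT. \]
For $\alpha\notin\Omega'$ with $\alpha\ge\beta$ we have $g(x')^{\alpha-\beta}=0$. Lemma \ref{lem-comp} therefore gives $v((\Lambda_{a,\beta}h)(x'))\ge T$. By Lemma \ref{lem-deg}(1), $J\Lambda_{a,\beta}h$ is a polynomial of degree at most $(n+1)\delta_j$. Its valuation at $x'$ is at least $T$, so it is tiny. This proves the claim.

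\smallskip\noindent{\em Tiny functions vanish.}
Let $\mu:=\min_{h\in V}v(h(x'))$. Then $\mu>(\Gamma-2)T>0$. Evaluate \eqref{eq-exp} at $x'$ for $h\in V$. Only the terms with $\beta\in\Omega'$ survive, so the claim gives $\mu\ge p\mu$. Hence $\mu=\infty$. Since $f_i=(f_iJ)/J\in V$, we get $f_i(x')=0$ for all $i$.
\end{proof}

\subsection{Balls of solutions versus better charts}\label{sec-charts}

We now turn to the algorithm. By adding an unknown for each gate, we may assume that the $f_i$ have total degree at most two. Take $N$ from Theorem \ref{thm-prec} with $d=3$, so that $\log N=\sigma^{O(1)}$. The system is solvable if and only if the set
\[ S:=\{x\in\cO^n \mid f_i(x)\equiv0\bmod t^N\text{ for all }i\} \]
is nonempty. Note that $S$ consists of the points at which all the functions in
\[ H:=\{X_1,\ldots,X_n,\ t^{-N}f_1,\ldots,t^{-N}f_m\} \]
take values in $\cO$.

For a chart $g$, let $W_g$ be the smallest $\F_p$-space that contains $H$ and is stable under all $\Lambda_{a,\beta}$. If $\deg g\le\delta$ and $\delta\ge N+3$, then Lemma \ref{lem-deg}(1) gives
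\begin{equation}\label{eq-W}
W_g\subseteq\{P/J \mid P\in R,\ \deg P\le(n+1)\delta\}.
\end{equation}
In particular, $W_g$ is finite.

\begin{definition}[Defect]
Let $x\in S$, and let $g$ be a chart with $g(x)\in\cO^n$ and $J(x)\ne0$. Let $B\ge0$ be the least integer such that $v(w(x))\ge-B$ for all $w\in W_g$. The {\em defect} $E(g,x)$ is the least integer $E\ge0$ such that
\[ v\big((\partial^\alpha w)(x)\big)\ge-B-E|\alpha|\qquad\text{for all }w\in W_g,\ \alpha\in\Omega. \]
\end{definition}

A small defect gives a large ball of solutions.

\begin{lemma}[Ball of solutions]\label{lem-ball}
Let $E=E(g,x)$ and $\rho:=(n+1)E+2$. There is an analytic map $\xi:t^\rho\cO^n\to S$ such that $g(\xi(\tau))=g(x)+\tau$. Moreover, $J(\xi(\tau))\neq0$ for all $\tau$.
\end{lemma}
\begin{proof}
We first show that $B\le nE+1$. Assume $B>0$. The space $W_g$ is spanned by $H$ and by components of its own elements, and $H$ is integral at $x$. So $v((\Lambda_{a,\beta}w)(x))=-B$ for some $w\in W_g$ and some $a,\beta$. Lemma \ref{lem-comp} gives
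\[ (p-1)-pB\ge-B-n(p-1)E, \]
which is the required inequality.

Since $J(x)\ne0$, there is a unique $\xi\in K[[\tau_1,\ldots,\tau_n]]^n$ with $\xi(0)=x$ and $g(\xi(\tau))=g(x)+\tau$. For $w\in W_g$ put $\widehat w:=w(\xi(\tau))\in K[[\tau]]$. We claim that, for every $k\ge1$, all coefficients of $\widehat w$ in total degree at most $k$ have valuation at least $-(B+E)k$.

For $k<p$ these coefficients are $(\partial^\alpha w)(x)/\alpha!$, and the claim follows from the definition of $E$. For $k\ge p$, use \eqref{eq-exp} to write
\[ \widehat w=\sum_{a,\beta}t^a(g(x)+\tau)^\beta\,\big(\widehat{\Lambda_{a,\beta}w}\big)^p . \]
The coefficients in question are thus $\cO$-linear combinations of $p$-th powers of coefficients in degree at most $\lfloor k/p\rfloor$, taken from elements of $W_g$. The claim follows by induction.

As $\rho\ge B+E+1$, each $\widehat w$ converges on $t^\rho\cO^n$, and $\widehat w(\tau)-w(x)\in t\cO$ there. Applying this to $w\in H$ shows that $\xi$ converges and takes values in $S$. The last assertion follows by differentiating $g(\xi(\tau))=g(x)+\tau$.
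\end{proof}

To handle a large defect we build a family of charts. It depends only on the input, and not on $x$. Put $d_j:=(5n^2p)^j(N+3)$. For each chart $g$ we fix an $\F_p$-basis of $W_g$, namely the one computed in Section \ref{sec-alg}. The arguments below work for any choice.

\begin{definition}[Reachable charts]\label{def-G}
Let $\cG_0:=\{X\}$. The set $\cG_{j+1}$ consists of $\cG_j$ and of all charts obtained from some $g\in\cG_j$ by replacing one entry with $t^eQ$. Here $0\le e\le3n^2p\,d_j$, and either $Q=J_g$, or $Q=P_\alpha$ for some $\alpha\in\Omega$ and some element $P/J_g$ of the basis of $W_g$.
\end{definition}

By \eqref{eq-W}, Lemma \ref{lem-deg}(2) and induction, the charts in $\cG_j$ have degree at most $d_j$.

\begin{lemma}[Better chart]\label{lem-gain}
Let $x\in S$ and $g\in\cG_j$, with $g(x)\in\cO^n$ and $v(J_g(x))\le0$. Then there is $g'\in\cG_{j+1}$ with $g'(x)\in\cO^n$ and
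\[ v(J_{g'}(x))\le v(J_g(x))-E(g,x). \]
\end{lemma}
\begin{proof}
In this proof all valuations are taken at $x$. We may assume that $E:=E(g,x)\ge1$. Replacing $g_i$ by $t^eQ$ multiplies the Jacobian by $t^e\partial_iQ$. So we need $i$, and $e,Q$ as in Definition \ref{def-G}, such that
\begin{equation}\label{eq-want}
e+v(Q)\ge0\qquad\text{and}\qquad e+v(\partial_iQ)\le-E .
\end{equation}

By minimality of $E$, some basis element $w=P/J$ and some $\alpha'\in\Omega$ satisfy $v(\partial^{\alpha'}w)<-B-(E-1)|\alpha'|$. Choose $|\alpha'|$ minimal. Then $\alpha'\ne0$, so we can write $\alpha'=\alpha+\mathbf e_i$. Put $h:=\partial^\alpha w$ and $b:=B+(E-1)|\alpha|\ge0$. Then
\[ v(h)\ge-b\qquad\text{and}\qquad v(\partial_ih)\le-b-E. \]

If $v(\partial_iJ/J)\le-E$, take $Q:=J$ and $e:=-v(J)$. Then \eqref{eq-want} holds, and $0\le e\le nd_j$.

Otherwise put $c:=2|\alpha|+1$, and take $Q:=P_\alpha=J^ch$ and $e:=b-c\,v(J)\ge0$. The first inequality in \eqref{eq-want} is clear. For the second, write
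\[ t^e\partial_iQ=t^eJ^c\,\partial_ih+c\,(t^eQ)\,\partial_iJ/J . \]
The first term has valuation at most $-E$, and the second has valuation greater than $-E$. So \eqref{eq-want} holds. Finally, $\partial_iQ=\theta_iQ/J$ and $v(J)\le0$ give
\[ e<-v(\partial_iQ)\le-v(\theta_iQ)\le\deg Q+nd_j\le3n^2p\,d_j .\qedhere \]
\end{proof}

\subsection{A solution with a short description}

Lemma \ref{lem-gain} alone does not stop the exchanges from continuing for exponentially long. We now show that polynomially many suffice, if we also move the point. Set
\[ \lambda:=2n(n+1),\qquad s:=\lambda\lceil\log_2(nN)\rceil+1. \]
Then $s$ and $\log d_s$ are $\sigma^{O(1)}$. By \eqref{eq-W}, the spaces $W_g$ for $g\in\cG_s$ have dimension $2^{\sigma^{O(1)}}$. So each exchange in Definition \ref{def-G} is specified by $\sigma^{O(1)}$ bits, and so is each chart in $\cG_s$. Hence we can fix an integer $\ell=\sigma^{O(1)}$ with
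\[ q^\ell>|\cG_s|\cdot d_s^{\,n}. \]
For $x\in S$ and $0\le j\le s$ define
\[ \Phi_j(x):=\max\{-v(J_g(x))\mid g\in\cG_j,\ g(x)\in\cO^n\}. \]
The chart $X$ shows that $\Phi_j(x)\ge0$. Also, $\Phi_j(x)$ is nondecreasing in $j$. If $j<s$ and $g$ attains $\Phi_j(x)$, then Lemma \ref{lem-gain} says that
\begin{equation}\label{eq-gain}
E(g,x)\le\Phi_{j+1}(x)-\Phi_j(x).
\end{equation}

\begin{lemma}[Typical point of a ball]\label{lem-typ}
Let $j\le s$, $g\in\cG_j$, $u\in\cO^n$ and $\rho\ge0$. Suppose that $\xi:t^\rho\cO^n\to S$ is analytic and $g(\xi(\tau))=u+\tau$. Then some $y\in S$ satisfies $\Phi_s(y)-\Phi_j(y)\le n\rho+\ell$.
\end{lemma}
\begin{proof}
The map $\xi$ is injective, and $J_g$ does not vanish on its image. For $g'\in\cG_s$, the Jacobian determinant of $g'\circ\xi$ is $(J_{g'}/J_g)\circ\xi$. Let $U_{g'}$ be the open set of those $\tau$ for which $g'(\xi(\tau))\in\cO^n$ and this determinant has valuation at most $-n\rho-\ell$.

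Under $\xi$, a fibre of $g'\circ\xi$ in $U_{g'}$ injects into the nonsingular zeros of $n$ polynomials of degree at most $d_s$. By B\'ezout's inequality it has at most $d_s^{\,n}$ points. By Fact \ref{fact-meas}, the union of the $U_{g'}$ has measure at most $|\cG_s|\,d_s^{\,n}q^{-n\rho-\ell}<q^{-n\rho}$. So some $\tau\in t^\rho\cO^n$ lies outside this union.

For $y:=\xi(\tau)$ we get $\Phi_s(y)\le-v(J_g(y))+n\rho+\ell$. Since $g(y)\in\cO^n$, we also have $-v(J_g(y))\le\Phi_j(y)$.
\end{proof}

\begin{theorem}[Short description]\label{thm-short}
Put $\rho^*:=(n+1)(4n+2\ell+1)+2$. If $S\ne\emptyset$, then there are $g\in\cG_s$, a tuple $u\in\F[t]^n$ with entries of degree less than $\rho^*$, and a point $y\in S$, such that
\[ g(y)=u\qquad\text{and}\qquad J_g(y)\ne0. \]
\end{theorem}
\begin{proof}
Let $\gamma_j:=\min_{x\in S}(\Phi_s(x)-\Phi_j(x))$. This is a nonincreasing sequence of nonnegative integers. For any $x\in S$, Lemma \ref{lem-typ} applies with $g=X$, $\rho=N$ and $\xi(\tau)=x+\tau$. So $\gamma_0\le nN+\ell$.

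Suppose that $j+\lambda\le s$, and let $x$ attain $\gamma_j$. For some $i$ with $j\le i<j+\lambda$ we have $\Phi_{i+1}(x)-\Phi_i(x)\le\gamma_j/\lambda$. By \eqref{eq-gain}, a chart attaining $\Phi_i(x)$ has defect at most $\gamma_j/\lambda$ at $x$. Lemmas \ref{lem-ball} and \ref{lem-typ} now give
\[ \gamma_{j+\lambda}\le\gamma_i\le n\big((n+1)\gamma_j/\lambda+2\big)+\ell=\gamma_j/2+2n+\ell. \]
Iterating this $\lceil\log_2(nN)\rceil$ times yields $\gamma_{s-1}\le4n+2\ell+1$.

Let $x$ attain $\gamma_{s-1}$, and let $g$ attain $\Phi_{s-1}(x)$. By \eqref{eq-gain}, $E(g,x)\le4n+2\ell+1$. So the map $\xi$ of Lemma \ref{lem-ball} is defined on $t^{\rho^*}\cO^n$. Let $u$ be the truncation of $g(x)$ modulo $t^{\rho^*}$, and take $y:=\xi(u-g(x))$.
\end{proof}

\subsection{Recovering the solution-- Upper bound in Theorem \ref{thm-main}}\label{sec-alg}

It remains to compute $y\bmod t^N$ from $g$ and $u$. We first treat one unknown, using Berlekamp's subalgebra \cite{Ber}. Repeated and inseparable factors are allowed.

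\begin{lemma}[Roots in small space]\label{lem-root}
Let $\Psi\in\F[t,Y]$ be nonzero, of degree $2^{\sigma^{O(1)}}$. In polynomially many steps we can compute a list of $2^{\sigma^{O(1)}}$ elements of $\F[t]/(t^N)$ that contains the reduction of every root of $\Psi$ in $\cO$.
\end{lemma}
\begin{proof}
We may assume that $\Psi$ involves $Y$. We may also assume that it is monic in $Y$: multiply the roots by the leading coefficient, increase $N$ by the degree of that coefficient, and divide at the end.

Let $r$ bound the degrees of $\Psi$ in $t$ and in $Y$. Pass to the smallest extension of $\F$ with more than $r^2$ elements, which can be found by exhaustive search. At the end we discard the candidates not defined over the original field. So we assume that $q>r^2$.

Put $A:=\cO[Y]/(\Psi)$. The algebra $A[1/t]$ is a product of at most $r$ local algebras. In a local algebra, $z^q=z$ forces $z\in\F$. So $\cB:=\{z\in A[1/t]\mid z^q=z\}$ is the $\F$-span of the primitive idempotents. A nonzero $z\in\cB$ is not in $tA$, because $z=z^{q^i}$ for all $i$.

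\smallskip\noindent{\em Denominators.}
We claim that $\cB\subseteq t^{-b}A$ for $b:=2r^2$. A nontrivial idempotent comes from a factorization $\Psi=\Psi_1\Psi_2$ into coprime monic polynomials over $\cO$. Its denominator divides $\mathrm{Res}(\Psi_1,\Psi_2)$. This resultant divides the product of all nonzero differences of roots of $\Psi$, counted with multiplicity. Up to sign, that product is the lowest nonzero coefficient in $Z$ of $\mathrm{Res}_Y(\Psi(Y),\Psi(Y+Z))$. It is a polynomial in $t$ of degree at most $2r^2$, and the claim follows.

\smallskip\noindent{\em Computing $\cB$.}
Put $L:=q(N+b)$. Consider the $\F$-linear map $z\mapsto z^q-z$ from $t^{-b}A/t^LA$ to $t^{-qb}A/t^LA$. If $z^q-z=\eta\in t^LA$, then $z+\eta+\eta^q+\eta^{q^2}+\cdots$ lies in $\cB$. So reduction modulo $t^LA$ identifies $\cB$ with the kernel of this map. Linear algebra thus gives a basis $z_1,z_2,\ldots$ of $\cB$, modulo $t^LA$.

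\smallskip\noindent{\em Reading off a root.}
Let $y\in\cO$ be a root, and let $\varepsilon$ be the idempotent of its local factor. For $\zeta\in\F$ put $z:=\sum_i\zeta^iz_i$. For each other local factor, at most $r$ choices of $\zeta$ give $z$ the same value on that factor as on the factor of $y$. Since $q>r^2$, there are $\zeta,c\in\F$ with
\[ \varepsilon=1-(z-c)^{q-1}. \]
We try all pairs $(\zeta,c)$. The right pair gives $\varepsilon$ modulo $t^{qN}A$.

The multiplicity of $y$ is at most $r\le q$, so $Y^q\varepsilon=y^q\varepsilon$. Since $\varepsilon\notin tA$, one of its coordinates in the basis $1,Y,Y^2,\ldots$ has valuation at most $0$. Dividing the corresponding coordinate of $Y^q\varepsilon$ by it gives $y^q=y(t^q)$ modulo $t^{qN}$. This determines $y$ modulo $t^N$.

All of this uses only linear algebra and repeated squaring, on objects of size polynomial in $q$, $r$ and $N$.
\end{proof}

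\begin{proof}[Proof of the upper bound in Theorem \ref{thm-main}]
The algorithm runs through all descriptions of charts $g\in\cG_s$ and all $u\in\F[t]^n$ of degree less than $\rho^*$. Both have $\sigma^{O(1)}$ bits. For each pair it does the following.

\smallskip\noindent{\em (a) Compute $g$.}
This takes at most $s$ exchanges; a description that leads to a zero Jacobian is discarded. Each exchange needs a basis of $W_g$ for the current chart. The formula in the proof of Lemma \ref{lem-deg}(1) gives the matrices of the $\Lambda_{a,\beta}$, over $\F_p$, on the space in \eqref{eq-W} with $\delta=d_s$. Let $D'$ be the dimension of that space. Then $W_g$ is spanned by the images of $H$ under products of at most $D'$ of these matrices.

Suppose we have a basis for the span of all products of length at most $2^i$, the empty product included. Multiplying its elements in pairs and selecting a basis gives one for length at most $2^{i+1}$. Each basis has at most $D'^2$ elements. So $\lceil\log_2D'\rceil$ rounds yield $W_g$. The polynomial $P_\alpha$ is computed by \eqref{eq-rec}. For a given $\alpha$, this recursion is a product of at most $np$ explicit linear maps on polynomials of degree at most $2n^2pd_s$, and we multiply their matrices along a balanced tree.

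\smallskip\noindent{\em (b) Eliminate.}
For each $j\le n$, apply Fact \ref{fact-rel} to the $n+2$ polynomials
\[ t,\quad X_j,\quad Z_i:=t^{d_s}(g_i-u_i)\quad(1\le i\le n). \]
Linear algebra finds a nonzero relation $\sum_\alpha\Psi_\alpha(t,X_j)Z^\alpha=0$ of degree $2^{\sigma^{O(1)}}$. Let $\Psi^{(j)}$ be a nonzero $\Psi_\alpha$ with $|\alpha|$ minimal; this use of a lowest coefficient is as in \cite{Can90}.

Suppose that $g(y)=u$ and $J_g(y)\ne0$. Substitute for $X$ the formal series $\xi(\tau)$ with $\xi(0)=y$ and $g(\xi(\tau))=u+\tau$. The coefficient of $\tau^\alpha$ in the relation is then $t^{d_s|\alpha|}\Psi^{(j)}(t,y_j)$. So $y_j$ is a root of $\Psi^{(j)}$.

\smallskip\noindent{\em (c) Test the candidates.}
Apply Lemma \ref{lem-root} to each $\Psi^{(j)}$. Run through all ways of choosing one entry from each of the $n$ lists. Accept if some choice solves the system modulo $t^N$.

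\smallskip
If the algorithm accepts, then the system is solvable by Theorem \ref{thm-prec}. If the system is solvable, then the point $y$ of Theorem \ref{thm-short} is among the candidates, and the algorithm accepts. Each trial consists of polynomially many steps, and the sizes of all objects have a common bound $2^{\sigma^{O(1)}}$. By Fact \ref{fact-space}, the space used is polynomial.
\end{proof}

\subsection{Hardness-- Proofs of Theorem \ref{thm-main} and Corollary \ref{cor-main}}

Now $\F$ is fixed. For $0\le i<q$, define the section operator
\[ \pi_i\Big(\sum_kc_kt^k\Big):=\sum_kc_{qk+i}\,t^k. \]
Recall that $y^q=y(t^q)$ for $y\in\cO$. So, given $y\in\cO$, the equation
\begin{equation}\label{eq-sec}
y=Y_0^q+tY_1^q+\cdots+t^{q-1}Y_{q-1}^q
\end{equation}
has exactly one solution over $\cO$, namely $Y_i=\pi_i(y)$.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm-main}]
We reduce from the $\PS$-complete problem of evaluating a quantified Boolean formula $\mathsf Q_rz_r\cdots\mathsf Q_1z_1\,\phi$. Here $\phi$ is a 3-CNF with $c$ clauses.

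Let $P_0\in\F[z_1,\ldots,z_r]$ be the usual arithmetization of $\phi$. It has degree at most $3c$, has a circuit of size $O(c)$, and agrees with $\phi$ on $\{0,1\}^r$. Given $P_{j-1}$, let $A$ and $A'$ be its specializations at $z_j=0$ and $z_j=1$. Define
\[ P_j:=AA'\ \text{ if }\mathsf Q_j=\forall,\qquad P_j:=A+A'-AA'\ \text{ if }\mathsf Q_j=\exists. \]
Then $\deg P_j\le2^j\cdot3c$, and $P_r\in\{0,1\}$ is the truth value of the formula.

Let $Q=q^e$ be the least power of $q$ above $2^r\cdot3c$. Encode a polynomial $P(z_{j+1},\ldots,z_r)$ by $P(t,t^Q,t^{Q^2},\ldots)\in\cO$, and let $y_j$ be the code of $P_j$. By repeated squaring, $y_0$ has a circuit of polynomial size.

Write $P_{j-1}=\sum_{a<Q}z_j^aC_a$, and let $c_a$ be the code of $C_a(z_{j+1},\ldots,z_r)$. Then $y_{j-1}=\sum_{a<Q}t^ac_a(t^Q)$. Since $(1-t)^{Q-1}=1+t+\cdots+t^{Q-1}$, we obtain
\[ \pi_0^{\,e}(y_{j-1})=c_0,\qquad \pi_{q-1}^{\,e}\big((1-t)^{Q-1}y_{j-1}\big)=\sum_{a<Q}c_a . \]
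For the second identity, note that $\pi_{q-1}^{\,e}$ selects the exponents congruent to $Q-1$ modulo $Q$, and that $Q-1$ is the only such integer in $[0,2Q-2]$.

The right-hand sides are the codes of $A$ and $A'$. So $y_j$ is obtained from $y_{j-1}$ with $O(e)$ ring operations and sections. Thus $y_r$ is computed by a circuit of polynomial size, with ring gates and section gates.

Introduce an unknown for each gate. Express each section by \eqref{eq-sec}, and use further unknowns to make all equations quadratic. These equations have exactly one solution over $\cO$. After adding $y_r=1$, they are solvable if and only if the formula is true.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
(1) A nontrivial zero can be scaled so that all its coordinates are in $\cO$ and one of them is $1$. So the problem is in $\PS$ by Theorem \ref{thm-main}.

For hardness, take a quadratic system over $\cO$ and homogenize it to degree two in $X$, with a new variable $X_0$. For each $i\ge1$ add a variable $Y_i$ and the equation
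\[ Y_i^2-X_0Y_i=tX_i^2. \]
This is a form of J.~Robinson's definition of the valuation ring; see \cite{ADF}. If $X_0=0$, parity of valuations forces $X_i=Y_i=0$ for all $i$. So we may take $X_0=1$. If $X_i\in\cO$, the equation has a solution $Y_i$ by Hensel's lemma. If $v(X_i)<0$ it has none: the right side has odd negative valuation, while a negative valuation of the left side is even. Hence the forms have a nontrivial zero over $K$ exactly when the system has a solution over $\cO$.

(2) The congruences are equivalent to the equations $f_i=t^kY_i$, and $t^k$ has a circuit of size $O(\log k)$. So the problem is in $\PS$. Conversely, Theorem \ref{thm-prec} reduces solvability of a quadratic system over $\cO$ to solvability modulo $t^N$, and the binary expansion of $N$ is computable in polynomial time.
\end{proof}

\section{Conclusion}

Solvability of polynomial equations over $\F_q[[t]]$ is $\PS$-complete, and so is the existence of $\F_q((t))$-points on projective varieties. The same operators account for both bounds. They make coefficient extraction expressible by equations, and they keep the degrees in the algorithm singly exponential.

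We do not know whether the whole existential theory of $\F_q((t))$, with a constant for $t$, is in $\PS$. It would suffice to show that every system solvable over $K$ has a solution with poles of order at most $2^{\sigma^{O(1)}}$. One could then clear the denominators and apply Theorem \ref{thm-main}.

Our hardness proof has no evident counterpart over $\Z_p$, which lacks an equation like \eqref{eq-sec}. It would be interesting to know whether solvability over $\Z_p$ is $\PS$-hard, or lies in $\CH$ as in the archimedean case.

\end{document}
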